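\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\OP}{{\rm OP}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[The Reconstruction Theorem without Orientability]
{Manifolds from Spectral Triples: The Reconstruction Theorem without
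Orientability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that three of Connes' conditions, namely regularity, the first order
condition and finiteness, force the algebra of a commutative spectral triple to
be the algebra of smooth functions on a manifold, and force its operator to be
elliptic. No orientation cycle, dimension, Dixmier trace, strong regularity or
compactness of the resolvent is assumed, and the algebra need not be unital.
This gives a spectral characterisation of all smooth manifolds without boundary,
and removes both supplementary hypotheses from Connes' reconstruction theorem.
Examples show that none of the three conditions can be omitted.

\vspace{3mm}\noindent{\bf Keywords:} Spectral triple, reconstruction theorem,
noncommutative manifold, regularity, orientability, heat operator.

\vspace{3mm}\noindent{\bf MSC (2020)} primary: 58B34; secondary: 46L87, 58J35
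\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper isolates the conditions on a commutative spectral triple which make
its algebra the algebra of smooth functions on a manifold. The motivation comes
from the search for noncommutative manifolds. New examples have often required
Connes' conditions to be adjusted, and the commutative case is where an adjusted
list can be tested against a known answer.

Graph $C^*$-algebras illustrate the problem. Pask and Rennie \cite{PR} used the
gauge action and a faithful trace to construct smooth spectral triples which are
often nonunital, and whose resolvents are usually compact only in a semifinite
sense. Versions of Connes' conditions adapted to these triples were given in
\cite{PRS}; see \cite{GGISV,R1} for other nonunital versions. One would like to
know whether such conditions still describe manifolds once units and compactness
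are given up, and which of the conditions are responsible.

Connes proposed his conditions in \cite{C1}. The first five are dimension, first
order, regularity, orientability, and finiteness with absolute continuity.
Rennie \cite{R0}, and Rennie and V\'arilly \cite{RV}, proposed to recover a
manifold by taking its coordinates from the Hochschild cycle in the
orientability condition. The first complete proof is due to Connes
\cite[Theorem 1.1]{C2}. It needs two supplementary hypotheses: the cycle is
antisymmetric, and every module endomorphism of the smooth domain is regular.
The second is called strong regularity, and Connes also proves a variant in
which it is replaced by a hypothesis on spectral multiplicity. The later
reconstruction theorems \cite{Ca,LRV} are deduced from his. All of these results
concern compact oriented manifolds, and we know of none which dispenses with the
cycle.

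We show that most of the hypotheses are unnecessary. Let $\A$ be a commutative
$*$-algebra with local units on a Hilbert space $\HH$, and let $\D$ be a
self-adjoint operator. Theorem \ref{mainthm} states that
$$\mbox{regularity}\ +\ \mbox{first order}\ +\ \mbox{finiteness}
\quad\Longrightarrow\quad \A=C_c^\infty(X)$$
for a smooth manifold $X$ without boundary, and that $\D$ is then a first order
elliptic differential operator on a vector bundle over $X$. Every manifold
occurs, whether or not it is compact or orientable. In the unital case,
finiteness means that the smooth domain of $\D$ is a finitely generated
projective Hermitian module, whose inner product integrates to the scalar
product of $\HH$ against some measure.

It follows that Connes' five conditions suffice without supplementary
hypotheses. It also follows that compactness and finite summability are
consequences of the three conditions. So for commutative algebras satisfying
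them, the semifinite framework of \cite{PR} produces only ordinary spectral
triples. If any one of the three conditions is omitted, $X$ need not be a
manifold without boundary.

{\bf We take the coordinates at a point from the symbol of $\D$, and use the
heat operator to prove that there are enough of them.} Given $x\in X$, we choose
$a_1,\dots,a_k\in\A$ which vanish at $x$ and form an orthonormal basis for one of
the quadratic forms determined by the symbol of $\D^2$ at $x$. Initially $k$ may
depend on both the point and the form. Regularity shows that, to infinite order
at $x$, the operator $\D$ differentiates in only these $k$ directions. We then
apply $t^{k/2}e^{-t\D^2}$ to a point mass at $x$, and restrict to the common zero
set of the $a_i$. The result converges uniformly as $t\to0$, which forces $x$ to
be an isolated zero. Finally, unitary groups carry this level set onto the
neighbouring ones at the level of $L^2$-spaces, and counting dimensions shows
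that each level set is locally one point.

Several tools come from \cite{C2}: automatic continuity as the source of a
Sobolev inequality, the smooth functional calculus, the computation of symbols
by conjugation with $e^{i\tau a}$, and the exponentiation of first order
operators by energy estimates. The last of these goes back to Nelson's
commutator theorem \cite{N}. In \cite{C2} derivations are exponentiated to flows
on $X$, and the multiplicity of the coordinates is controlled by Voiculescu's
obstruction to quasicentral approximate units. We use neither step, and our
unitary groups are not required to normalise $\A$.

The proof uses only standard functional analysis and the calculus recalled in
Section \ref{background}, where the conditions are also stated. Section
\ref{metric} constructs a metric and vector fields, and Section \ref{jets}
describes the action of $\D$ on distributions supported at a point. Section
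\ref{recon} contains the reconstruction theorem. Section \ref{conseq} treats
dimension and orientability, and gives the examples. The unitary groups are
constructed in the Appendix.

\section{Spectral Triples and Connes' Conditions}\label{background}

\subsection{Smoothness and Operators of Finite Order}

Let $\D$ be a self-adjoint operator on $\HH$. Inner products are linear in the
second variable. Put
$$\Lambda=(1+\D^2)^{1/2},\qquad \delta(T)=[\Lambda,T],\qquad
\HH_\infty=\bigcap_m\dom\D^m.$$
For $s\in\Z$ let $\HH_s$ be the completion of $\HH_\infty$ in the norm
$\|\xi\|_s=\|\Lambda^s\xi\|$. The scalar product identifies
$\HH_{-\infty}=\bigcup_s\HH_s$ with the dual of the Fr\'echet space
$\HH_\infty$, and we call its elements {\em distributions}.

For $m\geq0$, let $\OP^m$ consist of the linear maps
$T:\HH_\infty\to\HH_\infty$ such that $\delta^n(T)$ extends to a bounded map
$\HH_{s+m}\to\HH_s$ for all $n\geq0$ and $s\in\Z$. Put $\OP=\bigcup_m\OP^m$.
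These operators act on distributions. The following facts are standard, see
\cite[Appendix B]{CM} and \cite{CPRS}, and come from the identity
$\Lambda^sT=\sum_j\binom sj\delta^j(T)\Lambda^{s-j}$, $s\geq0$.

The algebra $\OP^0$ is the smooth domain $\bigcap_n\dom\delta^n$ of $\delta$ in
$\B(\HH)$, which is also the smooth domain of $[|\D|,\cdot\,]$. Each $\OP^m$ is
closed under adjoints, $\D\in\OP^1$, and for $s\geq1$
$$\OP^m\OP^n\subseteq\OP^{m+n},\qquad
[\Lambda^s,\OP^m]\subseteq\OP^{m+s-1}.$$
In particular $[\D^2,\OP^m]\subseteq\OP^{m+1}$. If $b_1,\dots,b_r\in\OP^0$ are
commuting self-adjoint operators and $f$ is smooth, then
$f(b_1,\dots,b_r)\in\OP^0$. This follows by Fourier inversion, since
$\|\delta^n(e^{i\tau\cdot b})\|$ grows polynomially in $\tau$.

\subsection{The Conditions}

An algebra $\A$ has {\em local units} if for any $b_1,\dots,b_r\in\A$ there is
$\phi\in\A$ with $\phi b_j=b_j\phi=b_j$ for all $j$. This includes unital
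algebras, and it is the notion of compact support used in \cite{PR,R1}.

\begin{defn}\label{triple} A commutative triple $(\A,\HH,\D)$ consists of a
commutative $*$-algebra $\A\subseteq\B(\HH)$ with local units, such that $\A\HH$
is dense in $\HH$, and a self-adjoint operator $\D$, such that every $b\in\A$
preserves $\dom\D$ and $[\D,b]$ is bounded.
\end{defn}

{\bf We assume nothing about the resolvent of $\D$.} Write the norm closure of
$\A$ as $C_0(X)$. The existence of local units shows that
$\A\subseteq C_c(X)$. It also shows that for each compact $K\subseteq X$ some
$\phi\in\A$ equals $1$ near $K$: take a local unit for finitely many elements
with no common zero in $K$.

\begin{defn}\label{conditions} Let $(\A,\HH,\D)$ be a commutative triple.

1) It is {\em regular} if $b$ and $[\D,b]$ lie in $\OP^0$ for all $b\in\A$.

2) It is {\em first order} if $[[\D,b],b']=0$ for all $b,b'\in\A$.

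3) It is {\em finite} if $\HH_c:=\A\HH_\infty$ is contained in $\HH_\infty$, and
there are a positive $\A$-valued Hermitian form $(\cdot|\cdot)$ on the
$\A$-module $\HH_c$ and a Radon measure $\mu$ on $X$ with the following
properties. For all $\xi,\eta\in\HH_c$,
$$\la\xi,\eta\ra=\int_X(\xi|\eta)\,d\mu,$$
and for each $b\in\A$ there are finitely many $\xi_j,\eta_j\in\HH_c$ with
\begin{equation}\label{frame}
b\xi=\sum_j(\eta_j|\xi)\,\xi_j\qquad\mbox{for all }\xi\in\HH_c.
\end{equation}
\end{defn}

Regularity is the condition called $QC^\infty$ in \cite{PR}. If $b=1$ on a set
$K$, we call the vectors in (\ref{frame}) a {\em frame over $K$}. For unital
$\A$, Equation (\ref{frame}) says that $\HH_\infty$ is finitely generated,
projective and self-dual for $(\cdot|\cdot)$. Thus $(\cdot|\cdot)$ is a Hermitian
structure in the sense of \cite[Section VI.1]{C}.

\begin{defn}[\cite{C1,C2}]\label{five} A unital commutative triple satisfies
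Connes' five conditions in dimension $p\geq1$, $p$ an integer, if it is regular,
first order and finite, and moreover:

a) the $n$-th singular value of $\Lambda^{-1}$ is $O(n^{-1/p})$;

b) $\int b\,d\mu={\rm Tr}_\omega(b\Lambda^{-p})$ for $b\in\A$, where
${\rm Tr}_\omega$ is a Dixmier trace;

c) there is a Hochschild cycle $\sum b_0\otimes\cdots\otimes b_p$ over $\A$ such
that the operator $\Gamma=\sum b_0[\D,b_1]\cdots[\D,b_p]$ is $1$ if $p$ is odd,
and is a self-adjoint unitary anticommuting with $\D$ if $p$ is even.
\end{defn}

These extra requirements are dimension, absolute continuity and orientability.
They will not appear again until Section \ref{conseq}.

\subsection{The Vector Bundle}

{\bf From here to the end of Section \ref{recon}, $(\A,\HH,\D)$ is a regular,
first order, finite commutative triple.} The next lemma is a local form of the
preliminary results in \cite{C2}.

\begin{lemma}\label{bundle}
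{\bf (i)} The measure $\mu$ has full support, and $\HH=L^2(X,E,\mu)$ for a
Hermitian vector bundle $E$ with nonzero fibres. The elements of $\HH_\infty$ are
continuous sections, they span every fibre, and $(\cdot|\cdot)$ is the pointwise
inner product.

{\bf (ii)} For each compact $K\subseteq X$ there are $s_0\geq0$ and $C$ such that
$\sup_{y\in K}|\xi(y)|\leq C\|\xi\|_{s_0}$ for all $\xi\in\HH_\infty$.

{\bf (iii)} If $b_0\in\A$, if $b_1,\dots,b_r\in\A$ are self-adjoint and $f$ is
smooth, then $b_0f(b_1,\dots,b_r)\in\A$. If $K\subseteq U\subseteq X$ with $K$
compact and $U$ open, there is $\chi\in\A$ with $0\leq\chi\leq1$, supported in
$U$ and equal to $1$ near $K$.
\end{lemma}

\begin{proof} Let $E_y$ be the quotient of $\HH_c$ by the null space of the form
$(\cdot|\cdot)(y)$, and write $\xi(y)$ for the class of $\xi$. A frame over $K$
gives $\sum_j\xi_j(y)\la\eta_j(y),\cdot\,\ra=1$ on $E_y$ for $y\in K$. Hence
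$\dim E_y=\sum_j(\eta_j|\xi_j)(y)$ on $K$, and the dimension is finite and locally
constant. Sections which form a basis at one point do so nearby, so the $E_y$ form
a Hermitian vector bundle. The map $\HH_c\to L^2(X,E,\mu)$ is isometric, and has
dense range because $\A$ is dense in $C_0(X)$. It extends to a unitary on $\HH$
under which $C_0(X)$ acts by multiplication. This action is faithful, so $\mu$
has full support and no fibre is zero. If $\xi\in\HH_\infty$ then
$\phi\xi\in\HH_c$ for all $\phi\in\A$, so $\xi$ is continuous. This proves (i),
and (\ref{frame}) now holds for all $\xi\in\HH_\infty$.

For (ii), take $\phi\in\A$ equal to $1$ on $K$. The map $\xi\mapsto\phi\xi$ from
$\HH_\infty$ to $C_0(X,E)$ has closed graph, since $\mu$ has full support. So it
is continuous.

For (iii), we show that every $F\in C_c(X)$ which preserves $\HH_\infty$ lies in
$\A$. Take a frame over $\supp F$ and put $n=\sum_j(\eta_j|\xi_j)\in\A$. Then
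$nF=\sum_j(\eta_j|F\xi_j)\in\A$. On $\supp F$ the function $n$ takes finitely many
values, all positive. So $F=P(n)nF\in\A$ for a suitable polynomial $P$. This
applies to $F=b_0f(b_1,\dots,b_r)\in\OP^0$, and also to $f(b_1)$ if $f(0)=0$. To
obtain $\chi$, approximate an Urysohn function by a self-adjoint element of $\A$
and compose with a smooth step function.
\end{proof}

\section{Constructing a Metric and Vector Fields}\label{metric}

For a Dirac operator, $-[\D,b]^2$ is the function $|db|^2$. In our situation it
need not be a scalar, as the direct sum of Dirac operators for two different
metrics shows. We first find a commutative algebra, larger than $\A$, in which
the metric takes its values. We then use the metric to define vector fields near
a point.

\subsection{The Metric}

Let $\CC$ be the $*$-algebra of those $T\in\OP$ which commute with $\A$ and
satisfy $\phi T=T$ for some $\phi\in\A$. By (\ref{frame}),
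$T\xi=T\phi\xi=\sum_j(\eta_j|\xi)T\xi_j$. So $T$ is a compactly supported
continuous section of $\End E$. In particular it is bounded on $\HH$, with norm
$\sup_y\|T(y)\|$. Let $\ZZ$ be the centre of $\CC$. It contains $\A$.

The first order condition gives $[\D,\A]\subseteq\CC$, the support condition
coming from $[\D,\phi b]=b[\D,\phi]+\phi[\D,b]$. The same computation and the
Jacobi identity show that for $P\in\OP$ and $T\in\CC$,
\begin{equation}\label{jacobi}
\mbox{if $T$ commutes with $[P,\A]$, then } [P,T]\in\CC.
\end{equation}
In particular $[\D,\ZZ]\subseteq\CC$. For $z,w\in\ZZ$ define
$$c(z)=i[\D,z],\qquad g(z,w)=\tfrac12\big(c(z)c(w)+c(w)c(z)\big),\qquad
\nabla_z=-\tfrac12[\D^2,z].$$
Then $c:\ZZ\to\CC$ is a derivation. If $z=z^*$ then $c(z)^*=c(z)$ and
$\nabla_z^*=-\nabla_z$.

\begin{prop}\label{central} For $z,w\in\ZZ$ we have
$$[\nabla_z,w]=g(z,w)\in\ZZ,\qquad [\nabla_z,\CC]\subseteq\CC.$$
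If $z=z^*$ and $\tau\in\R$, then $e^{i\tau z}$ preserves $\HH_\infty$, and on
$\HH_\infty$
\begin{equation}\label{conj}
\begin{split}
e^{-i\tau z}\D^2e^{i\tau z}&=\D^2-2i\tau\nabla_z+\tau^2g(z,z),\\
e^{-i\tau z}\nabla_we^{i\tau z}&=\nabla_w+i\tau g(w,z).
\end{split}
\end{equation}
\end{prop}

\begin{proof} We have $-2i\nabla_z=\D c(z)+c(z)\D$, and $c(z)$ commutes with $w$.
This gives $[\nabla_z,w]=g(z,w)$.

Let $z=z^*$. For $\xi\in\HH_\infty$ we have
$\D z^n\xi=z^n\D\xi+nz^{n-1}[\D,z]\xi$. Since $z$ is bounded and $\D$ is closed,
summing the exponential series gives
$$\D e^{i\tau z}\xi=e^{i\tau z}(\D+\tau c(z))\xi.$$
By iteration, $e^{i\tau z}\xi\in\HH_\infty$ and
$\|e^{i\tau z}\xi\|_s=O(|\tau|^s)$ as $|\tau|\to\infty$, for $s\geq0$. Squaring
$\D+\tau c(z)$ gives the first line of (\ref{conj}), and taking its commutator
with $w$ gives the second.

Now let $T\in\CC\cap\OP^m$ and $n>m$. As $T$ commutes with $z$,
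$$\ad\big((\D+\tau c(z))^2\big)^n(T)\,\xi
=e^{-i\tau z}\ad(\D^2)^n(T)\,e^{i\tau z}\xi.$$
The right side is $O(|\tau|^{m+n})$, because $\ad(\D^2)^n(T)\in\OP^{m+n}$. The
left side is a polynomial in $\tau$ in which $\tau^{2n}$ has coefficient
$\ad(g(z,z))^n(T)\xi$. Hence $\ad(g(z,z))^n(T)=0$. On each fibre $g(z,z)$ is a
Hermitian matrix, so $\ad(g(z,z))$ is diagonalisable, and $[g(z,z),T]=0$. Thus
$g(z,z)\in\ZZ$, and polarisation gives $g(\ZZ,\ZZ)\subseteq\ZZ$. Finally
$[\nabla_z,\CC]\subseteq\CC$ by (\ref{jacobi}).
\end{proof}

{\bf Remark} Any derivation $\partial$ from $\ZZ$ or $\CC$ into $\CC$ is local.
Indeed, if $T$ vanishes over an open set $U$ and $\chi\in\A$ is supported in $U$,
then $\chi\,\partial T=-(\partial\chi)T$, so $\partial T$ vanishes over $U$. If
$z\in\ZZ$ is idempotent over $U$, then $(2z-1)\partial z=0$ there, so $\partial z$
also vanishes over $U$.

\subsection{Vector Fields near a Point}\label{fields}

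Fix $x\in X$. The matrices $g(b,b')(x)$, for self-adjoint $b,b'\in\A$, are
Hermitian and commute. Fix one of their joint eigenspaces $V\subseteq E_x$, and
write $g_V(b,b')$ for the eigenvalue. Since $g_V(b,b)=\|c(b)(x)|_V\|^2$, the form
$g_V$ is positive semidefinite and has finite rank $k\geq0$. Choose self-adjoint
$a_1,\dots,a_k\in\A$ which form an orthonormal basis modulo its null space.
Functions equal to $1$ near $x$ lie in the null space, so we may assume that
$a_i(x)=0$. {\bf These choices remain in force until the proof of Theorem
\ref{mainthm}.}

The algebra $\ZZ\cap\OP^0$ contains $\A$ and $g(\A,\A)$, and is closed under the
functional calculus for smooth functions vanishing at $0$. Some self-adjoint
element of it has as its value at $x$ the projection onto $V$. Applying a smooth
step function to this element, we obtain $q\in\ZZ\cap\OP^0$ with $0\leq q\leq1$,
such that $q$ is a projection of constant rank over an open neighbourhood $U$ of
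$x$, and $q(x)E_x=V$.

Put $G_{ij}=g(a_i,a_j)$. After shrinking $U$ we have $\det G\geq1/2$ on
$qE|_U$. Let $\kappa$ be a real smooth function with $\kappa(t)=1/t$ for
$t\geq1/2$, and let $(G^{ij})$ be $q\,\kappa(\det G)$ times the adjugate of $G$.
Then $G^{ij}=G^{ji}$ is a self-adjoint element of $\ZZ\cap\OP^0$, and
$\sum_jG^{ij}G_{jl}=\delta_{il}q$ over $U$. Define
$$W_i=\tfrac12\sum_j\big(G^{ij}\nabla_{a_j}+\nabla_{a_j}G^{ij}\big),\qquad
L_iT=[W_i,T].$$
Then $W_i\in\OP^1$ and $W_i^*=-W_i$, so Proposition \ref{nelson} provides unitary
groups $e^{tW_i}$ which preserve $\HH_\infty$. By Proposition \ref{central},
$L_i$ is a $*$-derivation of $\CC$ with
$L_iz=\sum_jG^{ij}g(a_j,z)\in\ZZ$ for $z\in\ZZ$, and
\begin{equation}\label{conjW}
e^{-i\tau z}W_ie^{i\tau z}=W_i+i\tau L_iz\qquad(z=z^*\in\ZZ).
\end{equation}
Over $U$ we have
\begin{equation}\label{canonical}
L_ia_j=\delta_{ij}q,\qquad L_iq=0,\qquad c(q)=0.
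\end{equation}
By locality, identities in $\CC$ which hold on $qE|_U$ may therefore be
differentiated with the $L_i$.

For $z,w\in\ZZ$, the parts of $c$ and $g$ not accounted for by the $a_i$ are
$$c^\perp(z)=c(z)-\sum_ic(a_i)L_iz,\qquad h(z,w)=g(z,w)-\sum_ig(z,a_i)L_iw.$$
The form $h$ is symmetric and takes values in $\ZZ$. On $qE|_U$ we have
\begin{equation}\label{split}
\begin{gathered}
g(a_i,z)=\sum_jG_{ij}L_jz,\qquad h(a_i,z)=0,\qquad c^\perp(z)^2=h(z,z),\\
g(z,w)=h(z,w)+\sum_{i,j}G_{ij}(L_iz)(L_jw).
\end{gathered}
\end{equation}

\begin{lemma}\label{estimates} There is a constant $C$ such that, for all $i,j$
and all self-adjoint $z\in\ZZ$, the following hold on $qE|_U$:
$$\big|L_i(h(z,z))-2h(L_iz,z)\big|\leq C\,h(z,z),\qquad
\big([L_i,L_j]z\big)^2\leq C\,h(z,z).$$
\end{lemma}

\begin{proof} Put $g_i(z,w)=L_i(g(z,w))-g(L_iz,w)-g(z,L_iw)$. By (\ref{conj}) and
(\ref{conjW}), $e^{-i\tau z}[\D^2,W_i]e^{i\tau z}$ is a polynomial in $\tau$ of
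degree at most two, and the coefficient of $\tau^2$ is $-g_i(z,z)$. Since
$[\D^2,W_i]\in\OP^2$, there is $C_0$ with
$\|[\D^2,W_i]\zeta\|\leq C_0\|(1+\D^2)\zeta\|$ for all $\zeta\in\HH_\infty$. Take
$\zeta=e^{i\tau z}\xi$, divide by $\tau^2$ and let $\tau\to\infty$. This gives
$$\|g_i(z,z)\xi\|\leq C_0\|g(z,z)\xi\|,\qquad \xi\in\HH_\infty.$$

Let $y\in U$, and let $\omega$ be the character of $\ZZ$ given by a joint
eigenvector in $q(y)E_y$. It suffices to prove the two inequalities after applying
$\omega$. We have shown that the real symmetric form $\omega\circ g_i$ on the
self-adjoint part of $\ZZ$ is dominated by $C_0\,\omega\circ g$. Hence
\begin{equation}\label{cs}
|\omega(g_i(z,w))|\leq C_0\,\omega(g(z,z))^{1/2}\omega(g(w,w))^{1/2}.
\end{equation}
Given $z$, put $z'=z-\sum_j\omega(L_jz)a_j$. Then $\omega(L_jz')=0$ for all $j$.
Using (\ref{canonical}) and (\ref{split}) we find
\begin{align*}
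\omega(g(z',z'))&=\omega(h(z,z)),\\
\omega(g_i(z',z'))&=\omega\big(L_i(h(z,z))-2h(L_iz,z)\big),\\
\omega(g_i(z',a_l))&=\sum_j\omega\big(L_i(G_{lj}L_jz')-G_{lj}L_jL_iz'\big)
=\sum_j\omega(G_{lj})\,\omega([L_i,L_j]z).
\end{align*}
Now apply (\ref{cs}) to the pairs $(z',z')$ and $(z',a_l)$. The result follows,
since the matrix $\omega(G_{lj})$ and its inverse $\omega(G^{lj})$ are bounded
independently of $\omega$.
\end{proof}

\section{Distributions Supported at a Point}\label{jets}

In this section we show that the inequalities of Lemma \ref{estimates} force
$c^\perp$ and the brackets $[L_i,L_j]$ to vanish to infinite order at $x$. As a
result, $\D$ acts on the derivatives of a point mass as a Dirac operator on
$\R^k$ would.

\subsection{Vanishing to Infinite Order}

For $T\in\CC$ the matrix $T(x)$ commutes with $q(x)$, and so preserves $V$.

\begin{defn} An element $T\in\CC$ is $n$-flat if
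$(L_{i_1}\cdots L_{i_m}T)(x)$ vanishes on $V$ for all $0\leq m<n$ and all
$i_1,\dots,i_m$. It is flat if it is $n$-flat for every $n$.
\end{defn}

\begin{lemma}\label{order} Let $S,T\in\CC$ be self-adjoint.

{\bf (i)} If $-S\leq T\leq S$ on $qE|_U$ and $S$ is $n$-flat, then $T$ is
$n$-flat.

{\bf (ii)} If $T^2\leq S$ on $qE|_U$ and $S$ is flat, then $T$ is flat.
\end{lemma}

\begin{proof} Multiply $S$ and $T$ by $\chi q$, where $\chi\in\A$ is supported in
$U$, equals $1$ near $x$, and satisfies $0\leq\chi\leq1$. This does not affect
flatness, so we may assume that the inequalities hold in $\B(\HH)$.

For a unit vector $v\in V$, extend $R\mapsto\la v,R(x)v\ra$ from $\CC$ to a state
$\omega_v$ of $\B(\HH)$. Given $i_1,\dots,i_m$, define for $R\in\CC$ and
$t\in\R^m$
$$f_R(t)=\omega_v\big(e^{t_1W_{i_1}}\cdots e^{t_mW_{i_m}}\,R\,
e^{-t_mW_{i_m}}\cdots e^{-t_1W_{i_1}}\big).$$
Applying the expansion (\ref{taylor}) of the Appendix $m$ times gives
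$$f_R(t)=\sum_{|\beta|<n}\frac{t^\beta}{\beta!}
\la v,(L_{i_1}^{\beta_1}\cdots L_{i_m}^{\beta_m}R)(x)v\ra+O(|t|^n).$$
So $R$ is $n$-flat if and only if $f_R(t)=O(|t|^n)$ for every choice of $v$, $m$
and $i_1,\dots,i_m$. In case (i) we have $|f_T|\leq f_S$, and in case (ii) we
have $|f_T|^2\leq f_{T^2}\leq f_S$.
\end{proof}

Define
$$Q=\D+i\sum_jc(a_j)W_j,\qquad\mbox{so that}\qquad
i[Q,z]=c^\perp(z)\quad(z\in\ZZ).$$

\begin{prop}\label{flat} For all $z,w\in\ZZ$, the elements $h(z,w)$,
$c^\perp(z)$ and $[L_i,L_j]z$ are flat.
\end{prop}

\begin{proof} By linearity and polarisation it suffices to treat $z=w=z^*$. We
first show that $c^\perp(z)(x)$ vanishes on $V$. For self-adjoint $b\in\A$, the
square of the Hermitian matrix $c^\perp(b)(x)|_V$ is
$g_V(b,b)-\sum_ig_V(a_i,b)^2$, which is zero by the choice of the $a_i$.
Therefore
$$q(x)(Qb\xi)(x)=b(x)\,q(x)(Q\xi)(x),\qquad b\in\A,\ \xi\in\HH_\infty.$$
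By (\ref{frame}), there is then a linear map $Q_0$ on $E_x$ with
$q(x)(Q\xi)(x)=Q_0\xi(x)$. For $z\in\ZZ$ this gives
$q(x)c^\perp(z)(x)=i[Q_0,z(x)]$. The left side commutes with $z(x)$, and $z(x)$
is Hermitian, so $[Q_0,z(x)]=0$. This proves the claim, and by (\ref{split})
every $h(z,w)$ is $1$-flat.

Suppose that every $h(z,w)$ is $n$-flat, where $n\geq1$. By Lemmas
\ref{estimates} and \ref{order}(i), $L_i(h(z,z))-2h(L_iz,z)$ is $n$-flat. So
$L_i(h(z,z))$ is $n$-flat for each $i$, and $h(z,z)$ is $(n+1)$-flat. By
induction every $h(z,w)$ is flat. The other two statements follow from Lemma
\ref{order}(ii), together with (\ref{split}) and Lemma \ref{estimates}.
\end{proof}

\subsection{Derivatives of a Point Mass}

Fix a compact neighbourhood $K\subseteq U$ of $x$, and let $s_0$ be as in Lemma
\ref{bundle}(ii). For $v\in E_x$ define $u_v\in\HH_{-s_0}$ by
$\la u_v,\xi\ra=\la v,\xi(x)\ra$. Then $Tu_v=u_{T(x)v}$ for $T\in\CC$. Put
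$$N_{-1}=0,\qquad N_0=\{u_v:v\in V\},\qquad N_{j+1}=N_j+\sum_iW_iN_j\quad(j\geq0).$$
Since $W_i\in\OP^1$, we have $N_j\subseteq\HH_{-s_0-j}$.

\begin{prop}\label{module} Let $w\in N_j$ and $u\in N_0$.

{\bf (i)} $\D w\in N_{j+1}$. If $T\in\CC$ and $T(x)|_V=0$, then
$Tw\in N_{j-1}$.

{\bf (ii)} $\nabla_{a_i}w-W_iw\in N_j$, and
$\ad(\D^2)^l(a_i)w\in N_{j+2l-2}$ for $l\geq2$.

{\bf (iii)} $a_iW_iu=-u$ for each $i$, and $\D^2u+\sum_iW_i^2u\in N_1$.
\end{prop}

\begin{proof} Let $\VV$ be the space of $B\in\OP$ such that $[B,z]$ is a flat
element of $\CC$ for every $z\in\ZZ$. It contains $\CC$. By Proposition
\ref{flat} it also contains
\begin{equation}\label{vertical}
Q,\qquad [W_i,W_l],\qquad \nabla_z-\sum_ig(z,a_i)W_i\quad(z\in\ZZ).
\end{equation}
The identity $[[W_i,B],z]=L_i[B,z]-[B,L_iz]$ shows that
$[W_i,\VV]\subseteq\VV$.

Let $B\in\VV$. Flat elements annihilate $N_0$, so $zBu=Bzu$ for $z\in\ZZ$. In
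particular $bBu=b(x)Bu$ for $b\in\A$. By (\ref{frame}), $\la Bu,\xi\ra$ then
depends only on $\xi(x)$, so $Bu=u_v$ for some $v\in E_x$. Taking $z=q$ shows that
$v\in V$. Thus $\VV N_0\subseteq N_0$. Commuting $B$ past the $W_i$, we obtain
$\VV N_j\subseteq N_j$ for all $j$ by induction.

Let $\PP_m$ be the span of all products of elements of $\VV$ and at most $m$
factors $W_i$. We have shown that $\PP_mN_j\subseteq N_{j+m}$ and
$[W_i,\PP_m]\subseteq\PP_m$. By (\ref{vertical}), $\D$ and every $\nabla_z$ lie in
$\PP_1$. This gives the first part of (i). The second is clear for $j=0$, and
follows by induction from $TW_i=W_iT-L_iT$.

By (\ref{vertical}), $\nabla_{a_i}=\sum_lG_{il}W_l+B$ with $B\in\VV$. Now
$G_{il}$ acts on $N_0$ as the scalar $\delta_{il}$, so the induction just used
gives $(G_{il}-\delta_{il})N_{j+1}\subseteq N_j$. This proves the first part of
(ii). Next,
$$[\D^2,\nabla_{a_i}]=\sum_l\big(-2\nabla_{G_{il}}W_l+G_{il}[\D^2,W_l]\big)
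+[\D^2,B]\in\PP_2.$$
So $\ad(\D^2)^2(a_i)\in\PP_2$, and each further commutator with $\D^2$ raises the
index by at most two. This proves (ii).

Finally $a_iW_iu=W_ia_iu-(L_ia_i)u=-u$. Modulo $N_1$,
$$\D^2u\equiv-\sum_{i,l}c(a_i)c(a_l)W_iW_lu\equiv-\sum_{i,l}G_{il}W_iW_lu
\equiv-\sum_iW_i^2u,$$
where the second step uses $[W_i,W_l]\in\VV$.
\end{proof}

\section{The Reconstruction Theorem}\label{recon}

This section is devoted to the proof of our main result. The components of a
manifold are allowed to have different dimensions.

\begin{thm}\label{mainthm} Let $(\A,\HH,\D)$ be a commutative triple which is
regular, first order and finite. Then $X$ is a metrisable smooth manifold without
boundary, and $\A=C_c^\infty(X)$. The bundle $E$ is smooth, $\mu$ is a smooth
positive density, $\HH_c=C_c^\infty(X,E)$, and $\D$ acts on $\HH_c$ as a first
order elliptic differential operator. Each fibre $E_x$ is an orthogonal sum of
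subspaces, on each of which the symbol of $\D$ is a Clifford action for some
Euclidean metric on $T_x^*X$.

Conversely, for every second countable smooth manifold $M$ without boundary,
$C_c^\infty(M)$ is the algebra of such a triple.
\end{thm}

We must show that $a=(a_1,\dots,a_k):X\to\R^k$ is a chart near $x$. We do this
first for the level set through $x$, and then for the others.

\subsection{The Heat Operator and Isolated Zeros}

Estimates in this subsection refer to $0<t\leq1$.

\begin{lemma}\label{heat} For $b\in\A$, $w\in\HH_{-s}$ with $s\geq0$, and
$n\geq1$,
$$\Big\|be^{-t\D^2}w-\sum_{l<n}\frac{t^l}{l!}e^{-t\D^2}\ad(\D^2)^l(b)w
\Big\|_{s_0}=O\big(t^{(n-s-s_0)/2}\big).$$
\end{lemma}

\begin{proof} Apply Taylor's formula on $[0,t]$ to
$r\mapsto e^{-(t-r)\D^2}be^{-r\D^2}w$, viewed in a Sobolev space of sufficiently
negative order. The difference to be estimated equals
$$\int_0^t\frac{(t-r)^{n-1}}{(n-1)!}\,
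e^{-(t-r)\D^2}\ad(\D^2)^n(b)\,e^{-r\D^2}w\,dr.$$
Here $\ad(\D^2)^n(b)\in\OP^n$. One of the two heat operators has time at least
$t/2$, and so gains $n+s+s_0$ derivatives with norm $O(t^{-(n+s+s_0)/2})$. The
other is a contraction on every Sobolev space.
\end{proof}

\begin{prop}\label{isolated} The point $x$ is isolated in
$Y=\{y\in K:a(y)=0\}$.
\end{prop}

\begin{proof} For a distribution $w$, let $F_w(t)$ be the restriction to $Y$ of
$e^{-t\D^2}w\in\HH_\infty$. We view it in the Banach space $C(Y,E)$. Call
$\sigma\in\R$ {\em admissible} if
$$F_w(t)=O(t^{-\sigma-j/2})\qquad\mbox{for all }j\geq0\mbox{ and }w\in N_j.$$
The number $s_0$ is admissible, by Lemma \ref{bundle}(ii) and the inclusion
$N_j\subseteq\HH_{-s_0-j}$. No negative number is admissible, since for
$0\neq v\in V$
$$\la v,F_{u_v}(t)(x)\ra=\|e^{-t\D^2/2}u_v\|^2\geq\|e^{-\D^2/2}u_v\|^2>0.$$
Suppose that $x$ is not isolated in $Y$. We obtain a contradiction by showing
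that if $\sigma$ is admissible, then so is $\sigma-1/4$.

Apply Lemma \ref{heat} with $b=a_i$, $w\in N_j$ and $n$ large, and restrict to
$Y$, where $a_i=0$. By Proposition \ref{module}(ii), each term with $l\geq2$ is
$O(t^{1-\sigma-j/2})$. The term with $l=1$ is $-2tF_{W_iw}(t)$ up to an error of
the same size. Therefore
\begin{equation}\label{recursion}
2tF_{W_iw}(t)=F_{a_iw}(t)+O(t^{1-\sigma-j/2}),\qquad w\in N_j.
\end{equation}
Let $u\in N_0$. By Proposition \ref{module}(iii), and (\ref{recursion}) with
$w=W_iu$,
$$F_u'(t)=-F_{\D^2u}(t)=\sum_iF_{W_i^2u}(t)+O(t^{-\sigma-1/2})
=-\frac k{2t}F_u(t)+O(t^{-\sigma-1/2}).$$
That is,
\begin{equation}\label{ode}
\frac d{dt}\big(t^{k/2}F_u(t)\big)=O\big(t^{k/2-\sigma-1/2}\big).
\end{equation}

We claim that $F_u(t)=O(t^{-\sigma+1/4})$. If $\sigma\geq(k+1)/2$, this follows by
integrating (\ref{ode}) from $t$ to $1$. If $\sigma<(k+1)/2$, the right side of
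(\ref{ode}) is integrable at $0$. So $t^{k/2}F_u(t)$ converges in $C(Y,E)$ as
$t\to0$, to a continuous section $\Phi$.

Let $y\in Y$ with $y\neq x$, and choose $b\in\A$ with $b(x)=0$ and $b(y)=1$. Fix
$n>2s_0$. By Proposition \ref{module}(i), $b^{2n}\D^{2l}u=0$ for $l<n$, and so
$\ad(\D^2)^l(b^{2n})u=0$ for $l<n$. Lemma \ref{heat}, applied to $b^{2n}$, shows
that $F_u(t)(y)\to0$. Hence $\Phi$ vanishes on $Y\setminus\{x\}$. As $x$ is not
isolated, $\Phi=0$. We may therefore integrate (\ref{ode}) from $0$ to $t$, and
the claim follows in this case too.

The claim is the required estimate for $j=0$. Suppose that
$F_w(t)=O(t^{-\sigma+1/4-m/2})$ for all $w\in N_m$ and $m\leq j$. If $w\in N_j$
then $a_iw\in N_{j-1}$, so (\ref{recursion}) gives
$F_{W_iw}(t)=O(t^{-\sigma+1/4-(j+1)/2})$. By induction, $\sigma-1/4$ is
admissible.
\end{proof}

\subsection{Building a Chart}

\begin{prop}\label{chart} There are an open neighbourhood $\Omega$ of $x$ and an
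open ball $B\subseteq\R^k$ such that $a:\Omega\to B$ is a homeomorphism. In this
chart, every element of $\A$ is smooth, every element of $C_c^\infty(\Omega)$ lies
in $\A$, and $\mu$ has a smooth positive density.
\end{prop}

\begin{proof} If $k=0$ then $x$ is isolated in $X$ and we take $\Omega=\{x\}$.
Let $k\geq1$. By Proposition \ref{isolated} we may shrink $K$ so that $x$ is the
only zero of $a$ in $K$. Choose $r>0$ with $|a|>r$ on the boundary of $K$, and put
$$B=\{s\in\R^k:|s|<r\},\qquad \Omega=K\cap a^{-1}(B).$$
Then $\Omega$ is open and $a:\Omega\to B$ is proper. Choose $\chi\in\A$ supported
in the interior of $K$ and equal to $1$ on $K\cap\{|a|\leq r\}$. For
$\theta\in C_c^\infty(B)$ put $\tilde\theta=\chi\,\theta(a)\in\A$. This function
equals $\theta\circ a$ on $\Omega$ and vanishes elsewhere.

By (\ref{conjW}) and Fourier inversion,
$[W_i,\theta(a)]=\sum_l(\partial_l\theta)(a)L_ia_l$. Also $L_i\chi$ vanishes on
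$a^{-1}(B)$, where $\chi$ is idempotent. So (\ref{canonical}) gives
\begin{equation}\label{chain}
[W_i,\tilde\theta q]=\widetilde{\partial_i\theta}\,q.
\end{equation}
For $\xi,\eta\in\HH_\infty$, define a complex measure on $B$ by
$\rho_{\xi,\eta}(\theta)=\la\xi,\tilde\theta q\eta\ra$. Its total variation is at
most $\|\xi\|\|\eta\|$. Since $W_i^*=-W_i$, Equation (\ref{chain}) says that
\begin{equation}\label{deriv}
\partial_i\rho_{\xi,\eta}=\rho_{W_i\xi,\eta}+\rho_{\xi,W_i\eta}.
\end{equation}
Thus all derivatives of $\rho_{\xi,\eta}$ are finite measures. By the Sobolev
embedding theorem on $B$, $\rho_{\xi,\eta}$ is a smooth function, and
$(\xi,\eta)\mapsto\rho_{\xi,\eta}$ is continuous from
$\HH_\infty\times\HH_\infty$ to $C^\infty(B)$.

Let $n=\dim V$ and take a frame over $K$. For $b\in\A$ we have
$\sum_j(\eta_j|qb\xi_j)=nb$ on $\Omega$. So the image of $b\mu|_\Omega$ under $a$
has the smooth density
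$$\mu_s(b):=\frac1n\sum_j\rho_{\eta_j,b\xi_j}(s),\qquad s\in B.$$
This is nonnegative if $b\geq0$ on $\Omega$, so $\mu_s$ extends to a finite
positive measure on $X$. By properness, $\mu_s$ is supported in
$\Omega\cap a^{-1}(s)$. By construction,
$$\int_\Omega b\,d\mu=\int_B\mu_s(b)\,ds,\qquad
\rho_{\xi,\eta}(s)=\int(\xi|q\eta)\,d\mu_s.$$
Hence the Hermitian form $(\xi,\eta)\mapsto\rho_{\xi,\eta}(s)$ on $\HH_\infty$ has
rank $n\cdot\#\supp\mu_s$, which may a priori be infinite.

By (\ref{deriv}), the function
$(t,s)\mapsto\rho_{e^{tW_i}\xi,\,e^{tW_i}\eta}(s)$ on $\R\times B$ is annihilated
by $\partial_t-\partial_{s_i}$. Writing $\epsilon_i$ for the standard basis of
$\R^k$, we get
$$\rho_{\xi,\eta}(s+t\epsilon_i)=\rho_{e^{tW_i}\xi,\,e^{tW_i}\eta}(s)
\qquad\mbox{whenever } s,\ s+t\epsilon_i\in B.$$
Since $e^{tW_i}$ is a bijection of $\HH_\infty$, the rank is independent of $s$.
Now $\supp\mu_0\subseteq\{x\}$, and the $\mu_s$ are not all zero because
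$\mu(\Omega)>0$. So every $\mu_s$ is a nonzero point mass, at a point
$y(s)\in\Omega$ with $a(y(s))=s$.

For $b\in\A$, the function $b(y(s))=\mu_s(b)/\mu_s(\chi)$ is smooth in $s$. In
particular $y:B\to\Omega$ is continuous. Its image is the fixed point set of
$y\circ a$, so it is closed in $\Omega$. It also carries $\mu|_\Omega$, which has
full support. Therefore $y(B)=\Omega$, and $y$ is the inverse of $a|_\Omega$. The
elements of $C_c^\infty(\Omega)$ are the functions $\tilde\theta\in\A$, and the
density of $\mu$ is $\mu_s(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}] Proposition \ref{chart} gives a
chart for every choice of $x$ and $V$. The coordinates of each chart lie in $\A$,
so they are smooth in every other chart. Thus $X$ is a smooth manifold,
$\A\subseteq C_c^\infty(X)$, and equality follows by a partition of unity. In
particular, $k$ is the dimension of $X$ at $x$, whichever $V$ was chosen.

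Local bases of $E$ taken from $\HH_c$ have inner products in $\A$, and hence
smooth transition matrices. So $E$ is a smooth Hermitian bundle, and
$\HH_c=C_c^\infty(X,E)$. For $y\in X$, the map $b\mapsto c(b)(y)$ is a point
derivation of $C_c^\infty(X)$, so it depends only on $db(y)$. The formula
$$\D\sum_lb_l\xi_l=\sum_l\big(b_l\D\xi_l-ic(b_l)\xi_l\big),\qquad
b_l\in\A,\ \xi_l\in\HH_c,$$
now shows that $\D$ is a first order differential operator with smooth
coefficients and with symbol $db\mapsto c(b)$. The fibre $E_x$ is the orthogonal
sum of the joint eigenspaces $V$ of Subsection \ref{fields}. On $V$ we have
$c(b)(x)^2=g_V(b,b)$, and the basis $da_1,\dots,da_k$ of $T_x^*X$ is orthonormal
for $g_V$. So each $g_V$ is a Euclidean metric, and $\D$ is elliptic. The
fibrewise trace of $g$ is a Riemannian metric on $T^*X$, so $X$ is metrisable.

The converse is well known; see for example \cite{R1}. Give $M$ a complete
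Riemannian metric, and let $\D$ be the closure of $d+d^*$ on square integrable
forms. It is self-adjoint by \cite{Ch}. The first order condition is clear, and
finiteness follows from elliptic regularity. For $T=b$ or $[\D,b]$ with
$b\in C_c^\infty(M)$, the operator $\ad(\D^2)^n(T)$ is a compactly supported
differential operator of order at most $n$. It is therefore bounded from
$\HH_{s+n}$ to $\HH_s$ for all $s$, and this implies regularity by
\cite[Appendix B]{CM}.
\end{proof}

\section{Dimension and Orientability}\label{conseq}

We now return to the conditions which were not used. First, compactness is
automatic.

\begin{cor}\label{compact} Let $(\A,\HH,\D)$ be a regular, first order, finite
commutative triple, and let $b\in\A$. Then $b(1+\D^2)^{-1/2}$ is a compact
operator on $\HH$. If the components of $X$ meeting $\supp b$ have dimension at
most $p$, where $p\geq1$, then its $n$-th singular value is $O(n^{-1/p})$.
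\end{cor}

\begin{proof} By elliptic regularity, $b(1+\D^2)^{-1/2}$ maps $\HH$ boundedly into
the sections with one $L^2$ derivative and support in $\supp b$. The inclusion of
this space in $L^2$ is compact, with singular values $O(n^{-1/p})$.
\end{proof}

So a commutative semifinite spectral triple satisfying the three conditions is a
spectral triple in the original sense, whatever von Neumann algebra and trace
were used to define it. Next we obtain Connes' theorem without its supplementary
hypotheses.

\begin{cor}\label{connes} If a unital commutative triple satisfies Connes' five
conditions in dimension $p$, then $\A=C^\infty(X)$ for a closed orientable
manifold $X$ of dimension $p$.
\end{cor}

\begin{proof} By Theorem \ref{mainthm}, $X$ is a closed manifold and $\D$ is
elliptic. Weyl's law and condition a) of Definition \ref{five} show that no
component has dimension greater than $p$. On a component of dimension less than
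$p$, the operator $\Lambda^{-p}$ would be trace class. Then $\mu$ would vanish
there by b), contradicting Lemma \ref{bundle}(i).

Let $\sum b_0\otimes\cdots\otimes b_p$ be the cycle in c), and consider the tensor
field $\alpha=\sum b_0\,db_1\otimes\cdots\otimes db_p$. Given vector fields
$v_1,\dots,v_p$, a point $x$ and $1\leq j<p$, define a Hochschild cochain by
$$\psi(f_0,\dots,f_{p-1})=\Big(f_0\prod_{l<j}(v_lf_l)\cdot(v_jv_{j+1}f_j)
\cdot\prod_{l>j}(v_{l+1}f_l)\Big)(x).$$
Its coboundary vanishes on the cycle. By the Leibniz rule, this says that
$\alpha(v_1,\dots,v_p)(x)$ changes sign when $v_j$ and $v_{j+1}$ are exchanged. So
$\alpha$ is a complex $p$-form.

Choose $V$ and $a_1,\dots,a_p$ at $x$ as before, and write
$$\alpha(x)=\frac{\lambda}{p!}\sum_{\pi}{\rm sgn}(\pi)\,
da_{\pi(1)}\otimes\cdots\otimes da_{\pi(p)}.$$
On $V$ we have $\Gamma(x)=(-i)^p\lambda\,c(a_1)\cdots c(a_p)$. Since
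$\Gamma^2=1$, we get $\lambda^2=(-1)^{p(p+1)/2}$. Hence $i^{p(p+1)/2}\alpha$ is a
real $p$-form which vanishes nowhere.
\end{proof}

{\bf Remark} In Theorem \ref{mainthm}, several metrics $g_V$ may occur at one
point, as they do for a direct sum of Dirac operators. If $[\D,b]^2\in\A$ for all
$b\in\A$, there is only one, and $\D$ is an operator of Dirac type on a Riemannian
manifold. The same holds if $\dim X=p$ and $E$ has rank $2^{\lfloor p/2\rfloor}$,
since this is the least dimension of a Clifford module.

{\bf Remark} Suppose that $\A$ is central in a larger algebra of bounded operators
preserving $\HH_\infty$. By Theorem \ref{mainthm}, the larger algebra consists of
smooth sections of $\End E$. For instance, the gauge spectral triple of \cite{PR}
for a loop with $n$ edges has $C^*$-algebra $M_n(C(S^1))$, and its smooth centre
recovers the circle. Our results say nothing about noncommutative algebras whose
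centre is too small for finiteness to hold.

We finish by showing that each of the three conditions is needed.

{\bf Example (first order)} Let $\A$ be the algebra of even smooth functions on
$S^1=\R/2\pi\Z$, so that $X=[0,\pi]$. Let $\HH$ be the even part of $L^2(S^1)$,
and let $\D=(1-d^2/d\vartheta^2)^{1/2}$. Then $\HH_\infty=\A$, so the triple is
finite. It is regular, because the iterated commutators are restrictions of
pseudodifferential operators of order zero. However $X$ has a boundary.

{\bf Example (finiteness)} Let the same algebra act on all of $L^2(S^1)$, with
$\D=-i\,d/d\vartheta$. This triple is regular and first order. Moreover
$\HH_\infty=\A\oplus\A\sin\vartheta$ is a free module. So even projectivity is not
enough without the Hermitian structure.

{\bf Example (regularity)} Use coordinates $(x,\vartheta)$ on $(\R/2\Z)\times
S^1$. Let $\mathcal S$ be the space of smooth functions on this torus which vanish
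for $x\notin(0,1)$ and have mean zero in $\vartheta$. Then
$\A=C^\infty(\R/2\Z)\oplus\mathcal S$ is an algebra. Its spectrum $X$ is a
two-sphere with an arc joining the poles, which is not a manifold. Let $\HH$ be
the closure of $\A^2$ in the $L^2$-norm for Lebesgue measure. With Pauli matrices
$\sigma_j$, define on $\A^2$
$$\D=-i\sigma_1\partial_x-i\sigma_2\,\beta(x)\,\partial_\vartheta,\qquad
\beta(x)=(x(1-x))^{-2}\quad(0<x<1).$$
The commutators $[\D,b]$ lie in $M_2(\A)$, so the first order condition holds. We
show that the closure of $\D$ is self-adjoint and that $\HH_\infty=\A^2$, so that
finiteness holds also.

This is clear on functions independent of $\vartheta$. On the Fourier mode
$n\neq0$, we have the operator $\D_n=-i\sigma_1\partial_x+n\beta\sigma_2$ on
$(0,1)$. Put $\rho=|n|\beta$, so that $\rho\geq16$ and
$|\rho'|\leq2\rho^{3/2}\leq\rho^2/2$. Since
$\D_n^2=-\partial_x^2+\rho^2\pm\rho'\sigma_3$, we have
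$\|\rho\xi\|\leq\sqrt2\|\D_n\xi\|$ for compactly supported $\xi$. Now let $\xi$ be
in the maximal domain of $\D_n$, and let $\chi\in C_c^\infty(\R)$ equal $1$ near
$0$. Apply the inequality to $\chi(\rho/R)\rho^{j-1/2}\xi$ and let $R\to\infty$.
For real $j\geq0$ this gives
$$\|\rho^{j+1/2}\xi\|\leq C_j\big(\|\rho^j\D_n\xi\|+\|\rho^j\xi\|\big),$$
with $C_j$ independent of $n$. The case $j=0$ shows that
$\chi(\rho/R)\xi\to\xi$ in the graph norm, so $\D_n$ is essentially self-adjoint.
For $(\xi_n)\in\HH_\infty$, iteration gives
$\sum_{n\neq0}\|\rho^j\D_n^m\xi_n\|^2<\infty$ for all $j,m$. Using
$\partial_x=i\sigma_1(\D_n-n\beta\sigma_2)$, we get
$\sum_{n\neq0}\|\rho^j\partial_x^m\xi_n\|^2<\infty$ for all $j,m$. These
conditions characterise $\mathcal S^2$.

\appendix
\section{Unitary Groups on the Smooth Domain}

The following is a form of Nelson's commutator theorem \cite{N}. We give the proof
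because we need the groups to act on every Sobolev space.

\begin{prop}\label{nelson} Let $W\in\OP^1$ satisfy $W^*=-W$. There is a unitary
group $e^{tW}$ on $\HH$ which preserves $\HH_\infty$ and satisfies
$\|e^{tW}\xi\|_s\leq e^{C_s|t|}\|\xi\|_s$ for $s\geq0$. For $\xi\in\HH_\infty$,
the path $e^{tW}\xi$ is differentiable in $\HH_\infty$, with derivative
$We^{tW}\xi=e^{tW}W\xi$. If $T\in\OP$ and $\ad(W)^l(T)$ is bounded for all
$l\geq0$, then for every $n$
\begin{equation}\label{taylor}
\Big\|e^{tW}Te^{-tW}-\sum_{l<n}\frac{t^l}{l!}\ad(W)^l(T)\Big\|
\leq\frac{|t|^n}{n!}\,\|\ad(W)^n(T)\|.
\end{equation}
\end{prop}

\begin{proof} For $0<\varepsilon\leq1$ put
$J_\varepsilon=(1+\varepsilon\Lambda)^{-1}$ and
$W_\varepsilon=J_\varepsilon WJ_\varepsilon$. This operator is bounded on every
$\HH_s$, and skew-adjoint on $\HH$. For $s\geq0$, the operator
$[\Lambda^s,W_\varepsilon]=J_\varepsilon[\Lambda^s,W]J_\varepsilon$ is bounded from
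$\HH_s$ to $\HH$, with norm at most a constant $C_s$ independent of $\varepsilon$.
So $\xi_t=e^{tW_\varepsilon}\xi$ satisfies
$$\Big|\frac d{dt}\|\xi_t\|_s^2\Big|
=2\,\big|{\rm Re}\,\la\Lambda^s\xi_t,[\Lambda^s,W_\varepsilon]\xi_t\ra\big|
\leq2C_s\|\xi_t\|_s^2,$$
and $\|\xi_t\|_s\leq e^{C_s|t|}\|\xi\|_s$. Moreover
$\|(W_\varepsilon-W)\xi\|_s\leq C_s'\varepsilon\|\xi\|_{s+2}$. The formula
$$e^{tW_\varepsilon}\xi-e^{tW_{\varepsilon'}}\xi
=\int_0^te^{(t-r)W_\varepsilon}(W_\varepsilon-W_{\varepsilon'})
e^{rW_{\varepsilon'}}\xi\,dr$$
then shows that $e^{tW_\varepsilon}\xi$ converges in $\HH_\infty$ as
$\varepsilon\to0$, locally uniformly in $t$. Define $e^{tW}\xi$ to be the limit.
The group law, unitarity, the bounds and the differential equation all pass to
the limit. Finally, the $l$-th derivative of $e^{tW}Te^{-tW}\xi$ is
$e^{tW}\ad(W)^l(T)e^{-tW}\xi$, so (\ref{taylor}) follows from Taylor's formula.
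\end{proof}

\begin{thebibliography}{00}

\bibitem{Ca} B. \'Ca\'ci\'c, {\em A Reconstruction Theorem for Almost-Commutative
Spectral Triples}, Lett. Math. Phys. {\bf 100} (2012) pp 181--202

\bibitem{CPRS} A. Carey, J. Phillips, A. Rennie, F. Sukochev, {\em The Local Index
Formula in Semifinite von Neumann Algebras I: Spectral Flow}, Adv. Math.
{\bf 202} (2006) pp 451--516

\bibitem{Ch} P. Chernoff, {\em Essential Self-Adjointness of Powers of Generators
of Hyperbolic Equations}, J. Funct. Anal. {\bf 12} (1973) pp 401--414

\bibitem{C} A. Connes, {\em Noncommutative Geometry}, Academic Press, 1994

\bibitem{C1} A. Connes, {\em Gravity Coupled with Matter and the Foundation of
Non-commutative Geometry}, Comm. Math. Phys. {\bf 182} (1996) pp 155--176

\bibitem{C2} A. Connes, {\em On the Spectral Characterization of Manifolds},
J. Noncommut. Geom. {\bf 7} (2013) pp 1--82

\bibitem{CM} A. Connes, H. Moscovici, {\em The Local Index Formula in
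Noncommutative Geometry}, Geom. Funct. Anal. {\bf 5} (1995) pp 174--243

\bibitem{GGISV} V. Gayral, J. M. Gracia-Bond\'ia, B. Iochum, T. Sch\"ucker,
J. C. V\'arilly, {\em Moyal Planes are Spectral Triples}, Comm. Math. Phys.
{\bf 246} (2004) pp 569--623

\bibitem{LRV} S. Lord, A. Rennie, J. C. V\'arilly, {\em Riemannian Manifolds in
Noncommutative Geometry}, J. Geom. Phys. {\bf 62} (2012) pp 1611--1638

\bibitem{N} E. Nelson, {\em Time-Ordered Operator Products of Sharp-Time Quadratic
Forms}, J. Funct. Anal. {\bf 11} (1972) pp 211--219

\bibitem{PR} D. Pask, A. Rennie, {\em The Noncommutative Geometry of Graph
$C^*$-Algebras I: The Index Theorem}, J. Funct. Anal. {\bf 233} (2006) pp 92--134

\bibitem{PRS} D. Pask, A. Rennie, A. Sims, {\em Noncommutative Manifolds from
Graph and $k$-Graph $C^*$-Algebras}, Comm. Math. Phys. {\bf 292} (2009)
pp 607--636

\bibitem{R0} A. Rennie, {\em Commutative Geometries are Spin Manifolds}, Rev.
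Math. Phys. {\bf 13} (2001) pp 409--464

\bibitem{R1} A. Rennie, {\em Smoothness and Locality for Nonunital Spectral
Triples}, $K$-Theory {\bf 28} (2003) pp 127--165

\bibitem{RV} A. Rennie, J. C. V\'arilly, {\em Reconstruction of Manifolds in
Noncommutative Geometry}, arXiv:math/0610418

\end{thebibliography}

\end{document}
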